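\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.08in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}

\title[A negatively curved plane with no $C^{1,1}$ isometric immersion]{A Complete Negatively Curved Plane with No $C^{1,1}$ Isometric Immersion in Three-Dimensional Euclidean Space}
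\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 53A05, 35L65, 35D30}
\keywords{isometric immersion, negative curvature, Gauss--Codazzi equations, weak solutions, branch points, hyperbolic Monge--Amp\`ere equation}

\begin{document}

\begin{abstract}
We construct a smooth complete metric on $\R^2$, with strictly negative Gauss curvature and arbitrarily small total curvature, that has no isometric immersion
\[
 X\in C^{1,1}_{\mathrm{loc}}(\R^2;\R^3).
\]
Its Gauss--Codazzi system is therefore hyperbolic at every point and has no global locally bounded weak solution. At this regularity the Gauss map may have branch points, and the arguments of Hilbert and Efimov do not apply. Our obstruction allows any number of them. It rests on a local statement: if a thin patch of curvature lies across the rulings of an almost flat surface, and no bending escapes sideways, then the normal must turn through a fixed angle, however little curvature the patch carries. Infinitely many such patches force infinitely many oscillations of the normal on one fixed circle.
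\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $g$ be a smooth metric on $\R^2$ with Gauss curvature $K<0$. The second fundamental form of an isometric immersion of $g$ in $\R^3$ solves the Gauss--Codazzi system
\begin{equation}\label{eq:GC}
 \det\nolimits_g\II=K,
 \qquad
 \nabla_1\II_{2j}=\nabla_2\II_{1j}\quad(j=1,2),
\end{equation}
which is hyperbolic. The system makes sense in distributions when $\II$ is locally bounded. The corresponding class of immersions is the following.

\begin{definition}\label{def:immersion}
A $C^{1,1}$ isometric immersion of $g$ is a $C^1$ map $X$ into $\R^3$ such that $dX$ is locally Lipschitz and $\langle\partial_iX,\partial_jX\rangle=g_{ij}$.
\end{definition}

We impose no uniform bound on $\II$, no sign on its components, and no condition at infinity. Does every complete simply connected surface of negative curvature have such an immersion? We show that the answer is no.

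\begin{theorem}\label{thm:main}
For every $\omega>0$ there is a smooth complete metric $g$ on $\R^2$ such that
\[
 K<0\ \text{everywhere},\qquad K\to0\ \text{at infinity},\qquad \int_{\R^2}|K|\dd A<2\omega,
\]
and $(\R^2,g)$ has no $C^{1,1}$ isometric immersion in $\R^3$.
\end{theorem}

\subsection{Further results}

The theorem has two consequences for the existence theory of \eqref{eq:GC}. Both are proved in Section~\ref{sec:consequences}.

\begin{corollary}[No global weak solution]\label{cor:GC}
For the metric of Theorem~\ref{thm:main}, no symmetric tensor $\II\in L^\infty_{\mathrm{loc}}(\R^2)$ solves \eqref{eq:GC} in distributions.
\end{corollary}

\begin{corollary}[No interior curvature bounds]\label{cor:bounds}
Let $g$ be the metric of Theorem~\ref{thm:main} and let $M:\R^2\to(0,\infty)$ be continuous. Then some geodesic disc has no $C^{1,1}$ isometric immersion in $\R^3$ with $|\II|\le M$ almost everywhere.
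\end{corollary}

The classical theory concerns immersions of class $C^2$ or better. Hilbert \cite{Hilbert} excluded the hyperbolic plane, and Efimov \cite{Efimov} excluded every complete surface with $K\le-1$. Yau \cite{Yau} asked for conditions under which a complete negatively curved surface can be realized in $\R^3$. Sufficient conditions for a smooth immersion, involving the decay and the oscillation of $K$, were found by Hong \cite{Hong} and by Cao, Han, Huang and Wang \cite{CHHW}; see also the monograph \cite{HanHong}. In the class $C^1$, on the other hand, curvature is no obstruction, by the work of Nash and Kuiper \cite{Nash,Kuiper}.

The intermediate class $C^{1,1}$ has been approached from two sides. Chen, Slemrod and Wang \cite{CSW} treated \eqref{eq:GC} as a system of balance laws and constructed bounded weak solutions by compensated compactness. This program was continued by Cao, Huang and Wang \cite{CHW}, Christoforou and Slemrod \cite{CS}, and Li \cite{Li20,Li26}. These existence theorems all place structural conditions on the metric. Corollary~\ref{cor:GC} shows that global solvability in $L^\infty_{\mathrm{loc}}$ does require some condition beyond negative curvature, completeness and small total curvature.

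The second approach comes from the elasticity of thin sheets. The Gauss map of a $C^{1,1}$ saddle surface can have branch points, at which more than two asymptotic curves meet. Kirchheim \cite{Kirchheim} studied such points for the Monge--Amp\`ere equation. Shearman and Venkataramani \cite{SV} insert them to continue a pseudospherical surface where a smooth continuation would form a singular edge. Derfner, Kupferman and Maor \cite{DKM} proved that every negatively curved metric has local immersions with branch points of any order. Branching is thus a source of solutions that the classical nonexistence proofs do not control.

There are also local counterexamples. A smooth metric with no local smooth isometric immersion was given in \cite{OpenAI}. Luo and Wang \cite{LW} found one with no local $C^2$ isometric immersion; its curvature changes sign. A smooth metric with $K<0$ always has smooth local immersions \cite{HanHong}, so the obstruction in Theorem~\ref{thm:main} is global. To our knowledge, it is the first nonexistence theorem for smooth complete simply connected surfaces of negative curvature that allows branch points. We make no claim about metrics with $K\le-1$, or about immersions of class $W^{2,2}_{\mathrm{loc}}$.

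\section{Overview of the proof and the focusing mechanism}\label{sec:overview}

The mechanism is visible in the small-slope model
\[
 \det D^2u=-\eps\chi(x)\delta_0(y),
\]
where $\chi$ is a bump function. The curvature sits on a horizontal segment, which we call a \emph{dash}. Suppose that $u=ax^2/2$ below the dash, so that the rulings arrive vertically. Just above the dash one has $u_y=-\eps\chi/a$, and the rulings leave with slope
\[
 \frac{dx}{dy}=-\frac{u_{xy}}{u_{xx}}=\frac{\eps\chi'(x)}{a^2}.
\]
Since $\chi$ is not convex, some of them cross at a distance of order $a^2/\eps$. For $a\le1$ this is at most of order $1/\eps$, so the solution cannot be continued through a larger flat region.

We prove a version of this statement for arbitrary $C^{1,1}$ immersions. Give the dash length one and thickness $\eps$. Then $\int\sup_x\sqrt{|K|}\dd y=O(\eps)$, and a maximum principle shows that the dash cannot create oscillations of $u_x$ larger than $O(\eps)$. This holds whether or not the Gauss map branches. A degree argument then leaves two possibilities. Either a ruling escapes from the dash sideways, or the normal varies near the dash by at least an absolute constant $c$.

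Our metric is an almost flat cone of angle slightly more than $2\pi$. It carries dashes at rapidly increasing distances from the origin, in a dense set of directions, each perpendicular to the radius. A ruling along which the surface bends is a barrier, because other rulings cannot cross it. Each dash produces a barrier, and since the cone angle exceeds $2\pi$, two barriers eventually bound a sector of angle less than $\pi$. Nothing escapes sideways from a later dash in the middle of this sector. Every such dash therefore carries an oscillation of size $c$. We trace these oscillations back to one fixed circle, where they contradict the continuity of the normal.

The immersion satisfies no a priori bound, and its normal may vary by a large amount on arbitrarily thin sets. We therefore do not assume any convergence of Gauss maps. The rulings of the heuristic are replaced by limits of connected sets on which the normal is nearly constant.

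Section~\ref{sec:prelim} contains the maximum principle and the facts we need about the Gauss map. One stage of the metric is described in Section~\ref{sec:dash}, and the limiting rulings are constructed in Section~\ref{sec:creases}. Section~\ref{sec:crossing} shows that they pass through a dash, and Section~\ref{sec:bending} proves that a blocked dash forces bending. These results are assembled in Section~\ref{sec:stage} and iterated in Section~\ref{sec:iteration}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the Gauss map}

Let $X$ be a $C^{1,1}$ isometric immersion of a smooth metric with $K<0$, and let $N$ be its Gauss map. The Gauss formula and the Gauss equation hold almost everywhere. Thus $N$ has Jacobian $K$. For a unit vector $\nu$, the height function $z=\langle X,\nu\rangle$ satisfies
\begin{equation}\label{eq:darboux}
 |\nabla z|=|N\times\nu|,
 \qquad
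 \det\nolimits_g\nabla^2z=K\langle N,\nu\rangle^2.
\end{equation}
The oscillation of $N$ on a set is the diameter of its image. For a rectifiable curve $\Gamma$, we write $\cL(\Gamma)$ for the length of the curve $N\circ\Gamma$. A \emph{cross-cut} of a closed Jordan domain is a simple arc in it that meets the boundary exactly at its two ends.

If $Z$ is a Lipschitz tangent field along a rectifiable curve, then
\begin{equation}\label{eq:transport}
 \frac{d}{dt}\,dX(Z)=dX(D_tZ)-\langle dX(Z),\dot N\rangle N.
\end{equation}
Indeed, this holds along almost every translate of the curve in a chart, and its integrated form passes to uniform limits of curves with bounded speed. Two consequences will be used.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item If $Z$ is a parallel unit field along $\Gamma$, then $dX(Z)$ varies by at most $\cL(\Gamma)$.
\item If $\nu\in N(\Gamma)$, then $\langle X,\nu\rangle$ varies on $\Gamma$ by at most $2\cL(\Gamma)\diam\Gamma$.
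\end{enumerate}
For (T2), differentiate $\langle X-X(q_0),N\rangle$ along $\Gamma$, with $q_0\in\Gamma$.

A locally Lipschitz planar map whose Jacobian has one sign and is locally bounded away from zero is, up to a reflection, locally quasiregular. By Stoilow factorization \cite[Chapter~5]{AIM} it is open, and it is a local homeomorphism off a discrete set. This applies to $N$; compare \cite{DKM}.

\begin{lemma}[Level curves]\label{lem:levels}
Let $\nu$ be a unit vector and $f=|N-\nu|$. For every Borel set $E$,
\begin{equation}\label{eq:coarea}
 \int_0^1\cL(\{f=t\}\cap E)\dd t\le\int_E|K|\dd A.
\end{equation}
Let $O$ be a closed Jordan domain with rectifiable boundary. For almost every $t\in(0,1)$ with $\pi t^2>\int_O|K|$, the set $\{f=t\}\cap O$ consists of finitely many rectifiable cross-cuts and boundary points. If $\Omega$ is a component of $O\setminus\{f=t\}$ and $A\subset O$ is connected and disjoint from $\overline\Omega$, then one of the cross-cuts bounding $\Omega$ separates $\Omega$ from $A$.
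\end{lemma}

\begin{proof}
The area formula for $N$ and the coarea formula on the sphere give \eqref{eq:coarea}. For almost every $t$ the level set has locally finite length, avoids the branch points, and meets $\partial O$ in finitely many points. It is then a topological one-manifold. A closed curve in $\{f=t\}\cap O$ would bound a disc whose Gauss image is open and has its boundary in the circle $|\cdot-\nu|=t$. That image would have area at least $\pi t^2$, which is excluded. The last assertion holds for any finite family of noncrossing cross-cuts.
\end{proof}

\subsection{A maximum principle along geodesic slices}

The proof of the next lemma adds a rotation to a gradient in order to obtain an open map. This device is familiar from the study of Monge--Amp\`ere equations; see \cite[Chapter~2]{Kirchheim}.

\begin{lemma}[Finite speed]\label{lem:speed}
Let $g=dx^2+G^2dy^2$ near the closure of a bounded open set $U$. Let $z\in C^{1,1}$ satisfy $|\nabla z|\le1$ and $\det_g\nabla^2z=-k^2$, where $k\ge0$ is continuous. Suppose that, for a continuous $\lambda\ge0$,
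\[
 Gk+|G_x|\le\lambda(y)\quad\text{in }U,
 \qquad
 \int\lambda\dd y<\delta.
\]
Then every $q\in U$ is joined to $\partial U$ by a path on which $z_x>z_x(q)-\delta$ and, apart from its initial point, $y>y(q)$. The same holds with $y<y(q)$, and with $z_x<z_x(q)+\delta$.
\end{lemma}

\begin{proof}
We first show that if $\varphi$ is $C^1$ and $z_x-\varphi(y)$ has a local maximum at a point of $U$, then $|\varphi'|\le\lambda$ there.

In these coordinates $\nabla^2z=D^2z-E$, where $E$ is continuous, $E_{11}=0$ and $|E_{12}|=|G_xz_y/G|\le|G_x|$. Take a subsequential quadratic blow-up of $z$ at the point, and subtract the quadratic form with Hessian $E$. Hessian determinants are weakly continuous. We obtain a function $v$ on $\R^2$ with bounded Hessian such that
\[
 \det D^2v=-G^2k^2,\qquad v_x\le\mu y,\qquad v_x(0)=0,
\]
where $\mu=\varphi'-E_{12}$ and all coefficients are frozen at the point. The Lipschitz map $(v_x-\mu y,\,v_y+\mu x)$ has Jacobian $\mu^2-G^2k^2$. If this number were positive, the map would be open, although its first component has a maximum at the origin. Hence $|\mu|\le Gk$, as required.

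Now put $\Psi=z_x+\int_{y(q)}^y\lambda$ and $\delta'=\delta-\int\lambda$. Let $W$ be the component of $\{\Psi>\Psi(q)-\delta',\ y>y(q)\}$ that contains a small upper half-disc at $q$. If $W\subset U$, then for small $a>0$ the function $\Psi-a/(y-y(q))$ has an interior maximum in $W$. At that point $|\varphi'|>\lambda$, a contradiction. So $W$ reaches $\partial U$, which gives the path. The other statements follow by changing the sign of $y$ or of $z$.
\end{proof}

\section{The cone and the dashes}\label{sec:dash}

\subsection{Polar metrics}

We may assume that $\omega\le\pi/2$. Put
\[
 \Theta=2\pi+\omega,\qquad\gamma=\omega/100,\qquad\alpha=0.45\pi.
\]
Let $K(r,\theta)\le0$ be smooth and constant near $r=0$, with $\theta\in\R/\Theta\Z$. Then
\[
 g=dr^2+B^2d\theta^2,\qquad B_{rr}=-KB,\quad B(0,\theta)=0,\quad B_r(0,\theta)=2\pi/\Theta,
\]
is a smooth complete metric on the plane with curvature $K$. Fix a radial $K_0\le0$, supported in $\{r\le1\}$, for which $B_r=1$ when $r\ge1$. All our metrics will satisfy $K\le K_0$ and
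\begin{equation}\label{eq:total}
 \int|K|\dd A<\omega+\gamma.
\end{equation}
Thus $B_r\ge1$ for $r\ge1$, and $\int(B_r(\infty,\theta)-1)\dd\theta<\gamma$.

Let $\psi$ be the angle between a geodesic and $\partial_r$. Along the geodesic, $\theta$ is monotone and $|d\psi|=B_r|d\theta|$. Since $B\le rB_r$, the quantity $r\sin\psi$ does not increase while $r$ increases. In the region $r\ge1$ this gives two facts.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item On a geodesic leaving $\{r\le d\}$ one has $\sin\psi\le d/r$, and beyond radius $r$ the coordinate $\theta$ changes by at most $2d/r$.
\item Along a geodesic ray with initial angle $\psi$, the total change of $\theta$ is between $\psi-\gamma$ and $\psi$. Along a complete geodesic it is at least $\pi-\gamma$.
\end{enumerate}

\subsection{One stage}\label{subsec:stage}

The data of stage $n$ are a radius $r_n\ge1$, a curvature function $K_{n-1}$ vanishing for $r\ge r_n$, a direction $\theta_n$, a tolerance $\eta=\eta_n\le1/100$, and a number $b_n>0$. For a small $\eps=\eps_n$ set
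\begin{equation}\label{eq:scales}
 m=\frac{r_n}{\eta^2},\quad
 \rho=\rho_n=\frac{r_n}{\eta^4},\quad
 \ell=\frac\rho\eps,\quad
 L=\frac\ell{\eps^2},\quad
 R=\frac\ell{\eps^6},\quad
 r_{n+1}=\frac R{\eta^2}.
\end{equation}
Let $S_n=\{r=\rho_n\}$. Let $o$ be the point $(R,\theta_n)$, and let $\xi(\theta)$ be signed arclength from $o$ along the circle $\{r=R\}$. Fix $\chi\in C_c^\infty((0,1))$ with $\chi\ge0$ and $\int\chi=1$, and define
\begin{equation}\label{eq:dash}
 K_*=K_{n-1}-\frac1{\ell^2}\,\chi\Bigl(\frac{r-R}{\eps\ell}\Bigr)\chi\Bigl(\frac{\xi(\theta)}\ell\Bigr).
\end{equation}
The support of the last term is the dash. Its total curvature is comparable to $\eps$.

Until Section~\ref{sec:iteration} the stage is fixed, and geometric notions refer to the metric $g_*$ of curvature $K_*$ unless we say otherwise. Constants $C$ and $O(\cdot)$ are absolute, provided $\eps$ is small enough in terms of the data of the stage.

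The circle $\{r=R\}$ has geodesic curvature at most $2/R$. Let $D$ be the closed $3\eps\ell$-neighborhood of the geodesic segment of length $2\ell$ centered at $o$ and tangent to this circle. Then $D$ is convex, it contains the dash, and $r\ge R-3\eps\ell$ on $D$. The region
\[
 F=\{r>r_n\}\setminus D
\]
is flat.

Let $\cB_t$ be the closed ball of radius $t$ about $o$. Let $(\varrho,\phi)$ be geodesic polar coordinates about $o$, with $\phi=0$ in the direction $\partial_r$. On $\cB_{100L}$ we have $|\theta-\theta_n|\le C\eps^4$, and the total curvature is $O(\eps)$. By Gauss--Bonnet and triangle comparison, angles and holonomy in this ball agree with their Euclidean values up to $O(\eps)$, and distances between points of $\cB_t$ agree up to $O(\eps t)$. The field $\partial_r$ is parallel there up to $O(\eps)$, because it turns by $\int B_r\dd\theta=O(L/R)+O(\eps)$.

To make the curvature strictly negative, fix a smooth $\zeta$ with $0\le\zeta\le1$, equal to one on $[0,1/2]$ and to zero on $[1,\infty)$. We call a metric \emph{$\Lambda$-admissible} if
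\begin{equation}\label{eq:admissible}
 K=K_*-\kappa\,\zeta(r/r_{n+1})-\kappa'\quad\text{on }\{r<\Lambda\},
 \qquad 0<\kappa,\kappa'\le1/\Lambda.
\end{equation}
For large $\Lambda$, such a metric has constant curvature on $F\cap\{r<3R\}$.

\section{Creases in the flat limit}\label{sec:creases}

In Sections~\ref{sec:creases}--\ref{sec:bending}, $g_i$ is an $i$-admissible metric, and $X_i$ is a $C^{1,1}$ isometric immersion of $(\{r<i\},g_i)$ with $X_i(0)=0$ and Gauss map $N_i$. Thus $g_i\to g_*$ smoothly on compact sets. To avoid repeated extraction of subsequences, we take all limits along a fixed nonprincipal ultrafilter, and ``for large $i$'' refers to this ultrafilter. Limits of sets are Hausdorff limits. The map $Y=\lim X_i$ is $1$-Lipschitz.

A \emph{marked point} is a bounded sequence $(q_i)$. Its position is $\lim q_i$ and its normal is $\lim N_i(q_i)$. Two marked points are \emph{linked} if they are joined by paths on which the oscillation of $N_i$ tends to zero. A point of $F$ is \emph{planar} if $N_i$ converges uniformly to a constant near it. The planar points form an open set, and the constant is the same throughout each component. In particular there are only countably many planar normals.

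A marked point can be \emph{slid} along any path in $F$ that starts at its position. By a diagonal argument it is then linked, along the path, to a marked point at the first nonplanar point, or at the end of the path if there is no such point.

We show that the nonplanar points are ruled, as they are for the developable surfaces of Hartman and Nirenberg \cite{HN}. In this section $O$ denotes a compact subset of $F$ isometric to a convex plane domain.

\begin{lemma}[Visibility]\label{lem:visible}
There are numbers $\delta_i\to0$ with the following property. Let $\beta>0$, and let $\Gamma\subset O$ be a path that subtends an angle of at least $\pi+\beta$ at a point $q\in O\setminus\Gamma$. Then, for every unit vector $\nu$ and large $i$,
\begin{equation}\label{eq:visible}
 |N_i(q)\times\nu|\le C_\beta\Bigl(\sup_\Gamma|N_i-\nu|+\delta_i\Bigr).
\end{equation}
Consequently, if $N_i\to\nu$ uniformly on path-connected sets $C_i\subset O$, then every interior point of $\conv(\lim C_i)$ is planar, with normal $\nu$ or $-\nu$.
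\end{lemma}

\begin{proof}
There are two $g_i$-geodesics through $q$, at an angle bounded below in terms of $\beta$, each of which meets $\Gamma$ on both sides of $q$. Take Fermi coordinates $dx^2+G^2dy^2$ in which one of them is $\{y=0\}$. Apply Lemma~\ref{lem:speed} to $z=\langle X_i,\nu\rangle$ on a slightly larger convex domain. The curvature tends to zero there, so we may take $\delta=\delta_i\to0$.

The upward and downward paths from $q$ together separate the two halves of the geodesic. They therefore meet $\Gamma$, and $|z_x(q)|\le\sup_\Gamma|\nabla z|+\delta_i$. The two geodesics and \eqref{eq:darboux} give \eqref{eq:visible}.

Near an interior point of $\conv(\lim C_i)$, every point either belongs to $C_i$ or sees a path in $C_i$ under an angle of at least $\pi+\beta$, with $\beta$ fixed. This proves the last assertion.
\end{proof}

The next lemma is a form of Minkowski's integral formula. It requires no bound on the lengths of the curves.

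\begin{lemma}[Development]\label{lem:develop}
Let $O\subset\{r<3R\}$. Let $\Gamma_i$ be rectifiable cross-cuts of Jordan domains in $O$ with uniformly bounded perimeters, and let their ends be $p_i\to p$ and $q_i\to q$. If $\cL(\Gamma_i)\to0$, then
\[
 Y(q)-Y(p)=\lim dX_i|_{q_i}(q-p).
\]
\end{lemma}

\begin{proof}
Near $O$ the metric $g_i$ has constant curvature $-a_i\to0$. Let $d$ be the $g_i$-distance from $p_i$, and let $h=(\cosh(\sqrt{a_i}\,d)-1)/a_i$. Then $\nabla^2h=(1+a_ih)g_i$. Integrating \eqref{eq:transport} with $Z=\nabla h$ gives
\[
 dX_i|_{q_i}(\nabla h)=X_i(q_i)-X_i(p_i)+a_i\int_{\Gamma_i}h\dd X_i+o(1).
\]
Close $\Gamma_i$ by a boundary arc of its Jordan domain. The form $dh\wedge dX_i$ is bounded, so Stokes' theorem bounds the last integral uniformly in $i$. Finally, $\nabla h(q_i)\to q-p$.
\end{proof}

\begin{proposition}[Creases]\label{prop:crease}
Let $(q_i)$ be a marked point with normal $\nu$ and nonplanar position $p\in F$. There is a geodesic $\sigma$ through $p$, maximal in $F$, with the following properties.
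\begin{enumerate}[label=\textup{(\roman*)}]
\item All points of $\sigma$ are nonplanar. Every compact segment of $\sigma$ containing $p$ is a limit of path-connected sets that contain $q_i$ and on which $N_i\to\nu$ uniformly.
\item Paths on which the oscillation of $N_i$ tends to zero cannot cross, from one long side to the other, a thin rectangle whose midline lies in $\sigma$.
\item The map $Y$ sends $\sigma\cap\{r\le2R\}$ isometrically into a straight line perpendicular to $\nu$.
\end{enumerate}
Moreover, $Y$ is a local isometry into a plane near each planar point, and the plane is perpendicular to the planar normal. If a segment of planar points ends on $\sigma\cap\{r\le2R\}$, then $Y$ preserves the angle between this segment and $\sigma$.
\end{proposition}

We call $\sigma$ a \emph{crease}. By (i) and (ii), distinct creases are disjoint. Marked points on the same crease may have different normals.

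\begin{proof}
\textbf{Step 1: no extreme points.}
Let $p$ be interior to $O$. Let $\Omega_i(t)$ be the component of $q_i$ in $O\cap\{|N_i-N_i(q_i)|<t\}$, and put
\[
 V(O)=\bigcap_{t>0}\lim\Omega_i(t).
\]
If $t_i\to0$ slowly enough, then both $\Omega_i(t_i)$ and $\Omega_i(t_i/2)$ converge to $V(O)$, and $\delta_i=o(t_i)$. By Lemma~\ref{lem:levels} we can also arrange that the level set at height $t_i$ consists of cross-cuts with $\cL=o(t_i)$.

We claim that all extreme points of $\conv V(O)$ lie on $\partial O$. Otherwise a line cuts off a convex part $O'$ of $O$ whose interior meets $V(O)$, while the arc $O'\cap\partial O$ does not. Choose $x_i\in\Omega_i(t_i/2)$ converging to an interior point of $O'$. Choose $t_i$ so that Lemma~\ref{lem:levels} applies in $O'$ as well.

Then a level cross-cut of $O'$, with both ends on the cutting line, separates $x_i$ from $O'\cap\partial O$. It subtends an angle of at least $\pi+\beta$ at $x_i$, for a fixed $\beta$. If $\nu_i'$ is a normal on this cross-cut, \eqref{eq:visible} gives $|N_i(x_i)\times\nu_i'|=o(t_i)$. This contradicts $t_i/2\le|N_i(x_i)-\nu_i'|\le2t_i$.

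\medskip\noindent\textbf{Step 2: proof of (i) and (ii).}
By Lemma~\ref{lem:visible}, the interior of $\conv V(O)$ consists of planar points. So $p$ is on the boundary of this convex set, and by Step~1 it lies on a side that is a full chord of $O$.

Let $P$ be a thin rectangle with $p$ in its interior, whose midline lies in the interior of this chord. Then $P\cap\conv V(O)$ is either the midline or a closed half of $P$ with planar interior, and it contains $V(P)$. If $V(P)$ meets that planar interior, it contains the whole half. If not, Step~1 shows that it is the whole midline. Hence
\begin{equation}\label{eq:half}
 V(P)\text{ is the midline of $P$ or a closed half of }P.
\end{equation}

Let $\sigma$ be the maximal geodesic in $F$ containing the chord. Repeat the argument with $O$ a rectangle about any compact segment of $\sigma$ having $p$ in its interior. The set $V(O)$ contains a piece of $\sigma$ on both sides of $p$, so its side through $p$ again lies in $\sigma$. Thus \eqref{eq:half} holds for all sufficiently thin rectangles about such segments. A planar point of $V(P)$ interior to $P$ would be interior to $V(P)$, so $\sigma$ has no planar points. Letting the rectangles shrink slowly to a given segment proves (i).

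Paths that cross as in (ii) would meet the sets in (i) for a slightly longer segment. The convex hull of the limit of the unions would have a point of $\sigma$ in its interior. This contradicts Lemma~\ref{lem:visible}.

\medskip\noindent\textbf{Step 3: the map $Y$.}
Take $O=P$ as in \eqref{eq:half}. The sets $\Omega_i(t_i)$ stay away from one long side of $P$, so a level cross-cut in $\partial\Omega_i(t_i)$ separates them from it. For slowly decreasing $t_i$, these cross-cuts avoid compact subsets of the planar half, if there is one. They therefore converge to the midline. Every shorter rectangle has a subarc of them as a cross-cut between its short sides, and Lemma~\ref{lem:develop} gives (iii).

Near a planar point with normal $\nu_*$, the projection of $X_i$ to $\nu_*^\perp$ is a local diffeomorphism whose differential is within $o(1)$ of an isometry. Lifting segments shows that it is $(1+o(1))$-bi-Lipschitz on a fixed smaller ball. Hence $Y$ is an isometry there into a plane perpendicular to $\nu_*$.

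Finally, suppose that a planar segment ends on $\sigma$. Slide a marked point along it. For the resulting marked point, $V(P)$ is a half of $P$ that contains the end of the segment, and $Y$ is an affine isometry on this half.
\end{proof}

\section{Passage of creases through a dash}\label{sec:crossing}

In this section and the next we rescale so that $\ell=1$. Then
\[
 \rho=\eps,\qquad L=\eps^{-2},\qquad R=\eps^{-6},\qquad D\subset\cB_2.
\]
Let $c\in(0,1)$ be the absolute constant of Proposition~\ref{prop:bending}, whose proof is independent of this section. Put
\[
 s=\min\{b_n,\eta,c\}/100.
\]
We take $\eps$ small in terms of $s$.

\subsection{Good cross-cuts}

Let $\nu$ be a unit vector and let $T\subset(s,1)$ be an interval of length $s$. By Lemma~\ref{lem:levels} and Chebyshev's inequality, there are $t_i\in T$ with the following properties.
\begin{itemize}
\item The set $\{|N_i-\nu|=t_i\}$ consists in $\cB_L$ of cross-cuts with total $\cL\le\sqrt\eps$.
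\item Its part outside $D$ has $\cL\to0$.
\item For every planar normal $\nu_*$, one has $\lim t_i\ne|\nu\pm\nu_*|$.
\end{itemize}
For the last property, keep $t_i$ outside an open set of measure $s/4$ that contains these countably many values.

A sequence $\Gamma=(\Gamma_i)$ of cross-cuts from such level sets is called \emph{good}. Its normal $\nu_\Gamma$ is the normal of any marked point on it, and is defined up to an error $\sqrt\eps$.

\begin{lemma}[Straight legs]\label{lem:legs}
Follow a good cross-cut from one end until it first reaches $\cB_3$ or its other end. These subarcs converge into a single crease.

If $\Gamma$ meets $\cB_3$, call the segment of this crease between the end and $\cB_3$ a \emph{leg} of $\Gamma$, and let $v$ be its unit direction. Then $dX_i(v)\to\partial_vY$ at the end of $\Gamma_i$, and also at the first point of the subarc where $\varrho=L/100$.
\end{lemma}

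\begin{proof}
On the subarcs $N_i$ converges uniformly to a vector $\nu'$, and neither $\nu'$ nor $-\nu'$ is a planar normal. So the end lies on a crease $\sigma$. If the subarcs left a thin rectangle about $\sigma$, then, together with the sets of Proposition~\ref{prop:crease}(i), they would have a limiting convex hull with nonempty interior. Lemma~\ref{lem:visible} would make $\nu'$ or $-\nu'$ a planar normal. This proves the first assertion.

For the second, stop the subarc when it first reaches $\varrho=L/100$. It is then a cross-cut of the intersection of a thin rectangle with the annulus $L/100\le\varrho\le L$. Apply Lemma~\ref{lem:develop} at each of its ends, and use Proposition~\ref{prop:crease}(iii).
\end{proof}

Let $A_+$ and $A_-$ be the arcs $|\phi|\le0.48\pi$ and $|\phi-\pi|\le0.48\pi$ of $\partial\cB_L$. The next lemma uses the thinness of the dash.

\begin{lemma}[No turning back]\label{lem:cup}
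Let $\Gamma$ and $\Gamma'$ be good cross-cuts meeting $\cB_3$. Suppose that both ends of $\Gamma$ lie in $A_+$, or both in $A_-$, and that $\Gamma'$ lies in the region $U$ between $\Gamma$ and that arc. Then
\[
 |\nu_\Gamma\times\nu_{\Gamma'}|\le C\sqrt\eps.
\]
\end{lemma}

\begin{proof}
We treat $A_+$; the other case is symmetric. Use Fermi coordinates $g_i=dx^2+G^2dy^2$ along the geodesic $\theta=\theta_n$, with origin $o$. The slices $\{y=\mathrm{const}\}$ are perpendicular to this geodesic, and $G_{xx}=-KG$ with $G=1$ and $G_x=0$ at $x=0$.

The dash lies in $\{|x|\le2,\ |y|\le4\eps\}$, and $|K|\le C$ on it. Therefore $G\sqrt{|K|}+|G_x|$ is at most $C$ for $|y|\le4\eps$, and tends to zero elsewhere on $\cB_L$. Lemma~\ref{lem:speed} applies to height functions with $\delta=C\eps$.

Choose $q_i\in\Gamma_i$ and put $z=\langle X_i-X_i(q_i),N_i(q_i)\rangle$. On $\Gamma_i$ we have $|\nabla z|\le\sqrt\eps$, and $|z|\le C\sqrt\eps L$ by (T2). On $A_+$ we have $y>0.06L$. Hence a downward path from a point of $U\cap\{y\le L/20\}$ must leave $U$ through $\Gamma_i$, and so must the horizontal slice through that point. The first fact and Lemma~\ref{lem:speed} bound $z_x$. The second then bounds $z$:
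\[
 |z_x|\le C\sqrt\eps,\qquad|z|\le C\sqrt\eps L\qquad\text{on }U\cap\{y\le L/20\}.
\]

The limit of $z$ is affine along a leg of $\Gamma'$. Its slope there is thus $O(\sqrt\eps)$. By Lemma~\ref{lem:legs}, there is a point of $\Gamma_i'$ with $\varrho=L/100$ at which both $z_x$ and the derivative of $z$ in the direction of the leg are $O(\sqrt\eps)$. The leg makes an angle of at least $0.01\pi$ with the horizontal. So $|\nabla z|\le C\sqrt\eps$ at this point, and \eqref{eq:darboux} completes the proof.
\end{proof}

\subsection{Transmission}

We call a crease \emph{radial} if it meets $\{r\le m\}$.

\begin{lemma}[Transmission]\label{lem:transmit}
Suppose that two marked points, with normals $\nu_\pm$ satisfying $|\nu_+-\nu_-|\ge20s$, lie on radial creases that end on $D$. Then some crease runs from $\cB_3$ to infinity with $|\theta-\theta_n|\le\eta/4$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:crease}(i) there are paths $P_\pm$ in $\cB_L$, from $\partial\cB_L$ to $\cB_3$, on which $N_i\to\nu_\pm$. By (G1) they start at $\phi=\pi+O(\eps)$.

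For $0\le j\le4$ choose good levels of $|N_i-\nu_-|$ in $((2j+1)s,(2j+2)s)$. Let $\Gamma_j$ be the cross-cut that separates the sublevel component containing $P_-$ from $P_+$. These five cross-cuts are nested in order. Each meets $\cB_3$ and has an end at $\phi=\pi+O(\eps)$. Their normals $\nu_j$ have mutual distances between $s/2$ and $21s$. Let $\phi_j$ be the limiting angle of the other end of $\Gamma_j$.

Since $Y$ is Lipschitz, its derivatives along the lower legs, directed towards $o$, all lie within $O(\eps)$ of one unit vector $e$. Let $E_j$ be its derivative along the other leg of $\Gamma_j$, directed away from $o$. By Gauss--Bonnet, parallel transport along a cross-cut of $\cB_L$ differs by $O(\eps)$ from transport along a boundary arc. So Lemma~\ref{lem:legs} and (T1) give
\[
 E_j=\cos\phi_j\,e+\sin\phi_j\,(\nu_j\times e)+O(\sqrt\eps),
 \qquad\langle\nu_j,e\rangle=O(\sqrt\eps).
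\]
The Lipschitz bound for $Y$ at the ends of the legs gives $\langle E_j,E_k\rangle\ge\cos(\phi_j-\phi_k)-C\eps$. Combining the two relations,
\[
 \sin\phi_j\sin\phi_k\,|\nu_j-\nu_k|^2\le C\sqrt\eps.
\]
Two of the numbers $\sin\phi_1,\sin\phi_2,\sin\phi_3$ have the same sign. Hence $|\sin\phi_j|\le C\eps^{1/4}/s$ for some $j\in\{1,2,3\}$.

If $\phi_j$ were close to $\pi$, both ends of $\Gamma_j$ would lie in $A_-$. The region between $\Gamma_j$ and $A_-$ would contain $\Gamma_{j-1}$ or $\Gamma_{j+1}$, contrary to Lemma~\ref{lem:cup}. So $\phi_j$ is close to zero, and the corresponding leg makes an angle of less than $\eta/8$ with $\partial_r$. Its crease continues to infinity, and (G2) gives the bound on $\theta$.
\end{proof}

\section{A blocked dash forces bending}\label{sec:bending}

Let $W$ be the union of $\cB_L$ and the segments $\{\theta=\mathrm{const}\}$ from its points to $S_n$. A \emph{sideways ray} is a half of a crease that starts in $W$, stays in $\{r>m\}$, and goes to infinity with $\theta\to\theta_n+\tau$ for some $|\tau|\ge\alpha$. Here $\theta$ is continued along the ray. We say that the dash is \emph{blocked} if there is no sideways ray, and we assume this throughout the section.

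Consider a nonradial crease meeting $W$. By (G2) it is not a complete geodesic. It cannot have both ends on the convex set $D$. It is therefore a ray from $D$ to infinity, and by (G2) its initial angle with $\partial_r$ is at most $0.46\pi$.

\begin{lemma}[Two types of points]\label{lem:types}
A marked point with position $p\in\cB_L\setminus D$ and normal $\nu$ is linked, within $\{|\theta-\theta_n|\le\eta/2,\ r\le2R\}$, to a marked point whose position $p'$ satisfies
\[
 \langle Y(p)-Y(p'),\nu\rangle=0
\]
and one of the following conditions.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $p'\in S_n$ and $|Y(p)|\ge r(p)-3\eps$.
\item $p'\in\partial D$ and $r(p)\ge R-3\eps$. Moreover $|\phi(p)|\le0.47\pi$ if $\varrho(p)\ge1/(2\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Slide the marked point towards the origin until it reaches $S_n$, or $D$, or a crease at a point $p_1$. In the last case follow the crease to $S_n$ if it is radial, and to $D$ if it is not. The orthogonality follows from Proposition~\ref{prop:crease}.

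If we arrive at $D$, then $p$ is reached from $D$ by moving in directions within $0.46\pi$ of $\partial_r$. This gives (II).

Suppose that we arrive at $S_n$. The map $Y$ is straight and isometric on each of the at most two segments, and it preserves the turning angle $\psi$ at $p_1$. By (G1), $\sin\psi\le m/r(p_1)$. Therefore
\[
 |Y(p)-Y(p')|\ge r(p)-r(p_1)+(r(p_1)-\rho)\cos\psi\ge r(p)-2\rho.
\]
Since $|Y(p')|\le\rho=\eps$, we obtain (I).
\end{proof}

\begin{proposition}[Forced bending]\label{prop:bending}
There is an absolute constant $c>0$ such that, for small $\eps$, a blocked dash satisfies
\[
 \lim\osc_{\cB_L}N_i>c.
\]
\end{proposition}

\begin{proof}
Suppose that the limit is at most $c$.

\medskip\noindent\textbf{Step 1: reduction to a graph.}
All points of $\cB_L$ with $r\le R-5\eps$ are of type (I). Let $p_0=(R-5\eps,\theta_n)$ and $e=Y(p_0)/|Y(p_0)|$. The image $Y(\cB_L)$ has diameter at most $2L$, and $|Y|\le r$. Hence every marked point of type (I) satisfies
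\begin{equation}\label{eq:typeI}
 |\langle\nu,e\rangle|\le CL/R=C\eps^4,
 \qquad
 \langle Y(p),e\rangle=|Y(p)|+O(L^2/R)=r(p)+O(\eps).
\end{equation}
Each point of the dash is within $6\eps$ of the circle $r=R-5\eps$. It follows that $|\langle Y-Y(o),e\rangle|\le C\eps$ on the dash.

Take Cartesian coordinates in $\R^3$ with origin $X_i(o)$ and with $y$-axis along $e$. By \eqref{eq:typeI}, the vertical axis can be chosen within $2c$ of $N_i$ on all of $\cB_L$. Lifting segments from the origin, we represent a neighborhood of $o$ as the graph of a $C^{1,1}$ function $u=u_i$ over the disc of radius $L/2$. For large $i$,
\[
 |\nabla u|\le3c,\qquad\det D^2u=K(1+|\nabla u|^2)^2<0.
\]
The dash lies over $\{|x|\le2,\ |y|\le C\eps\}$. So Lemma~\ref{lem:speed} applies to $u$ with $G=1$ and $\delta=C\eps$.

Let $H=1/\eps$ and $\cR=[-100H,100H]\times[-H,H]$. The projection distorts distances by a factor $1+O(c^2)$. By \eqref{eq:typeI}, it sends the inward radial direction at $o$ close to $-e$. For small $c$, points of type (II) over $\partial\cR$ therefore lie within an angle $0.48\pi$ of the positive $y$-axis. Lemma~\ref{lem:types} and \eqref{eq:typeI} hold for every marked point. Hence, for large $i$, each point of $\partial\cR$ satisfies
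\begin{equation}\label{eq:boundary}
 |u_y|\le\eps,
 \quad\text{or}\quad
 y=H,\ |x|<100H\ \text{ and }\ |u-xu_x-Hu_y|\le C.
\end{equation}

\medskip\noindent\textbf{Step 2: a sign condition on the top side.}
We claim that
\begin{equation}\label{eq:sign}
 u_y\le-2\eps\ \text{on }[x_1,x_2]\times\{H\}
 \quad\Longrightarrow\quad
 u_x(x_1,H)\le u_x(x_2,H)+2\delta.
\end{equation}
Suppose not, and let $t$ be the mean of the two values of $u_x$. Lemma~\ref{lem:speed} gives a downward path from $(x_1,H)$ on which $u_x>t$, and one from $(x_2,H)$ on which $u_x<t$. The paths are disjoint, may be taken simple, and end on the other three sides of $\cR$.

Together with the top interval and an arc of those three sides, they bound a Jordan domain. Going counterclockwise around it from the lower arc, we have in turn
\[
 u_y\ge-\eps,\qquad u_x<t,\qquad u_y\le-2\eps,\qquad u_x>t.
\]
Thus $\nabla u$ has degree $+1$ at the point $(t,-3\eps/2)$. This is impossible for a Lipschitz map with negative Jacobian.

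\medskip\noindent\textbf{Step 3: smallness of $u_y$.}
We work on $y=H$. Suppose that $u_y(x_1)<-2\eps$. After a reflection in $x$ we may assume that $x_1\ge0$. Let $x_2>x_1$ be the first point with $u_y=-2\eps$, which exists by \eqref{eq:boundary}. Put $Q=u-xu_x$. By \eqref{eq:sign},
\[
 Q(x_2)-Q(x_1)=\int_{x_1}^{x_2}\bigl(u_x-u_x(x_2)\bigr)\dd x+x_1\bigl(u_x(x_1)-u_x(x_2)\bigr)\le2\delta x_2\le C.
\]
The second alternative in \eqref{eq:boundary} holds at both points. Therefore $u_y(x_1)\ge u_y(x_2)-C/H\ge-C\eps$.

The same argument applies to $-u$, so $|u_y|\le C\eps$ on $\partial\cR$. Since $\nabla u$ is an open map, $|u_y|\le C\eps$ on all of $\cR$.

\medskip\noindent\textbf{Step 4: the total curvature.}
We use the divergence structure of the Hessian determinant, as in the integral formula of Bernstein employed by Heinz \cite{Heinz}. For $\varphi\in C_c^\infty(\cR)$,
\[
 -\int\varphi\det D^2u=\frac12\int\bigl(\varphi_{yy}u_x^2-2\varphi_{xy}u_xu_y+\varphi_{xx}u_y^2\bigr).
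\]
Let $h=c/\eps$. Choose $\varphi\ge0$ equal to one over the dash and varying on scale one in $x$ and on scale $h$ in $y$. The left side is at least $\eps/C$. Thus
\[
 \eps\le C\bigl(c^2/h+c\eps+h\eps^2\bigr)=3Cc\eps,
\]
where $C$ does not depend on $c$. This is false for a small absolute constant $c$.
\end{proof}

\begin{corollary}\label{cor:blocked}
If the dash is blocked, then some crease runs from $\cB_L$ to infinity with $|\theta-\theta_n|\le\eta/2$. Moreover, for large $i$, every point of $\cB_L$ is joined to $S_n$ by a path in $\{|\theta-\theta_n|\le\eta,\ r\le2R\}$ on which the oscillation of $N_i$ is at most $\eta$.
\end{corollary}

\begin{proof}
Let $A$ be the arc $|\phi|\ge0.48\pi$ of $\partial\cB_L$. Let $(q_i)$ be a marked point with position in $D$ and normal $\nu$. We claim that $q_i$ is joined to $A$ in $\cB_L\cap\{|N_i-\nu|\le5s\}$.

If not, choose good levels of $|N_i-\nu|$ in $(s,2s)$ and in $(3s,4s)$. Lemma~\ref{lem:levels} gives cross-cuts $\Gamma'$ and $\Gamma$ that separate the respective sublevel components of $q_i$ from $A$. Their ends lie in $A_+$, and $\Gamma'$ lies between $\Gamma$ and $A_+$. Both meet $\cB_3$. Indeed, a good cross-cut that misses $\cB_3$ converges to a segment by Lemma~\ref{lem:legs}, and with both ends in $A_+$ it cannot separate $\cB_3$ from $A$. Their normals are at a distance between $s/2$ and $7s$, which contradicts Lemma~\ref{lem:cup}. The claim follows.

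Points of type (II) are linked to $D$. The link from a point of type (I) leaves $\cB_L$ through $A$. Hence every marked point of $\cB_L$ is joined to $A$ with a change of normal of at most $5s+o(1)$ along the way. Marked points on $A$ are of type (I), so they are linked to $S_n$. This proves the second assertion.

It also follows, by Proposition~\ref{prop:bending}, that two marked points on $A$ have normals at distance at least $c-10s\ge20s$. Slide each along $A$ towards the other until it reaches a crease. These creases are radial, because the nonradial ones do not meet $A$. If one of them continues outward to infinity, it has the required property by (G1). Otherwise both end on $D$, and Lemma~\ref{lem:transmit} applies.
\end{proof}

\section{The stage proposition}\label{sec:stage}

We now return to the original scale and turn the limiting statements into statements about a single immersion $X$. For an arc $J\subset\R/\Theta\Z$, possibly a point, let $J^+$ be its closed $\eta_n$-neighborhood.

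\begin{definition}\label{def:barrier}
A proper closed arc $J$ is an \emph{$n$-barrier} if $N$ has oscillation at least $b_n$ on every path that joins the two radial sides of the box
\[
 \{2r_n\le r\le2\rho_n,\ \theta\in J\}
\]
inside this box. An arc is \emph{free} at stage $n$ if it contains no $J^+$ with $J$ an $n$-barrier. A direction $\theta$ is \emph{enclosed} at stage $n$ if neither $[\theta-\alpha,\theta]$ nor $[\theta,\theta+\alpha]$ is free.
\end{definition}

A proper closed arc containing a barrier is a barrier. A path is called \emph{quiet} at stage $n$ if it lies in $\{r\le2\rho_{n+1}\}$ and $N$ has oscillation at most $\eta_n$ on it. The tolerance $\eta_{n+1}$, and hence $\rho_{n+1}$, is regarded as given.

\begin{proposition}[One stage]\label{prop:stage}
For every sufficiently small $\eps$ there are $b_{n+1}>0$ and $\Lambda_n>4\rho_{n+1}$ with the following property. Every $C^{1,1}$ isometric immersion of $\{r<\Lambda_n\}$, for every $\Lambda_n$-admissible metric, satisfies \textup{(i)--(iii)}.
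\begin{enumerate}[label=\textup{(\roman*)}]
\item If $J$ is an $n$-barrier of length at most $\pi$, then $J^+$ is an $(n+1)$-barrier.
\item At least one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The arc $\{\theta_n\}^+$ is an $(n+1)$-barrier, $\osc_{\cB_L}N\ge c$, and every point of $\cB_L$ is joined to $S_n$ by a quiet path with $\theta\in\{\theta_n\}^+$.
\item For some $\tau$ with $\alpha\le|\tau|\le\pi+\eta_n$, the arc $\{\theta_n+\tau\}^+$ is an $(n+1)$-barrier and the arc from $\theta_n$ to $\theta_n+\tau$ is free.
\end{enumerate}
\item Let $q\in S_{n+1}$, with $\theta(q)$ enclosed. Then $q$ is joined by a quiet path either to $S_n$ with $\theta\in\{\theta(q)\}^+$, or to $\cB_L$ with $\theta\in I^+$, where $I$ is a free arc with ends $\theta(q)$ and $\theta_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\eps$ as in the preceding sections. If the proposition fails for $b_{n+1}=1/i$ and $\Lambda_n=i$, for all sufficiently large integers $i$, we obtain a sequence $X_i$ as in Section~\ref{sec:creases}. We show that (i)--(iii) hold for large $i$, for any choice of barriers $J_i$ and points $q_i$. This is the required contradiction.

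\medskip\noindent\textbf{Step 1: barriers contain creases.}
Let $J_i\to J$ be $n$-barriers of length at most $\pi$. We claim that there is a \emph{fence} for $J$. By this we mean a connected set that joins $\{r=m\}$ to infinity, has $\theta$ within $\eta/2$ of $J$, and is contained either in one crease or in the union of two creases and $\cB_{3\ell}$. The second case occurs only if $\theta_n$ is within $7\eta^2$ of $J$.

Two marked points on the arc $\{r=m,\ \theta\in J\}$ have normals at distance at least $b_n$. Slide each towards the other until it reaches a crease. Each of these two creases has a half on which $\theta$ stays within $6\eta^2$ of $J$. If the crease meets $\{r\le3r_n\}$, this follows from (G1).

If it does not, both of its halves reach $S_n$. They cannot both have left $J$ by then, because Proposition~\ref{prop:crease}(i) would give paths across the box with oscillation tending to zero. So one half stays in $J$ up to $S_n$, and (G1) controls it afterwards.

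If one of the two chosen halves goes to infinity, it contains a fence. Otherwise both end on $D$. Then $\theta_n$ is within $7\eta^2$ of $J$, and Lemma~\ref{lem:transmit} completes the fence.

Beyond radius $r_{n+1}$ the fence is a single crease. By Proposition~\ref{prop:crease}(ii), paths with oscillation less than $1/i$ cannot cross the box of $J_i^+$ at stage $n+1$. This proves (i).

\medskip\noindent\textbf{Step 2: creases sweep free arcs.}
Consider a piece of a crease that lies in $\{r>m\}$ and starts in $W$. Let $I_i$ be arcs with one end $\theta_n$ that converge to the arc from $\theta_n$ to the final direction of this piece. Then $I_i$ is free for large $i$.

Otherwise $J_i^+\subset I_i$ for some barriers $J_i\to J$. Since $J$ is at distance at least $\eta$ from $\theta_n$, its fence lies in one crease. Our piece passes from one side of the fence to the other, so two creases cross. This is impossible.

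\medskip\noindent\textbf{Step 3: proof of (ii).}
If the dash is blocked, Proposition~\ref{prop:bending} and Corollary~\ref{cor:blocked} give (a). The barrier is obtained from the outgoing crease as at the end of Step~1.

Otherwise there is a sideways ray, and $|\tau|\le\pi+\eta$ by (G2). Beyond radius $r_{n+1}$, its $\theta$-coordinate is within $4\eta^2$ of $\theta_n+\tau$, by (G1). So $\{\theta_n+\tau\}^+$ is an $(n+1)$-barrier, and Step~2 gives the rest of (b).

\medskip\noindent\textbf{Step 4: proof of (iii).}
Slide $(q_i)$ towards the origin. If it reaches $S_n$ or $\cB_L$ before it meets a crease, we are done; in the second case the arc $I$ is too short to contain any $J^+$. Otherwise it reaches a crease $\sigma$.

If $\sigma$ is radial, follow it to $S_n$. By (G1), $\theta$ changes by at most $2\eta^2$. If $\sigma$ is not radial and meets $\cB_L$, follow it to $\cB_L$ and use Step~2. The function $r$ is convex along $\sigma$, so these paths are quiet.

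In the remaining case $\sigma$ is a complete geodesic in $\{r>m\}$ that misses $\cB_L$. By (G2), one of its halves changes $\theta$ by more than $\alpha$. Since $\theta(q_i)$ is enclosed, this half crosses a fence at a point outside $\cB_L$. Again two creases cross, so this case does not occur.
\end{proof}

\section{Iteration and proof of the main theorem}\label{sec:iteration}

\subsection{Construction of the metric}

Let $\eta_n=4^{-n}\min\{c,\gamma\}/100$. We call the indices $2^{k-1}\le n<2^k$ \emph{generation $k$}. As $n$ runs through generation $k$, let $\theta_n$ run through the odd multiples of $2^{-k}\Theta$.

Start with $K_0$, $r_1=1$ and $b_1=1$. At stage $n$, choose $\eps_n$ so small that Proposition~\ref{prop:stage} applies and that $R>2\Lambda_j$ for all $j<n$. The proposition supplies $b_{n+1}$ and $\Lambda_n$. Put
\[
 K_n=K_*-\kappa_n\zeta(r/r_{n+1}),
 \qquad0<\kappa_n\le2^{-n}\min_{j\le n}\Lambda_j^{-1}.
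\]
We take $\eps_n$ and $\kappa_n$ small enough that stage $n$ increases the total curvature by less than $2^{-n}\gamma$.

The functions $K_n$ converge smoothly on compact sets to a function $K$. It is strictly negative, tends to zero at infinity, and satisfies \eqref{eq:total}. Its metric $g$ is $\Lambda_n$-admissible at every stage, with $\kappa=\kappa_n$ and $\kappa'=\sum_{j>n}\kappa_j$. Write $\cB^n$ for the ball $\cB_L$ of stage $n$. These are disjoint closed topological discs.

Suppose that $g$ has a $C^{1,1}$ isometric immersion $X$. Then Proposition~\ref{prop:stage} applies to $X$ at every stage. By part (i), if stage $n$ produces a barrier $\{\theta\}^+$, then $[\theta-2\eta_n,\theta+2\eta_n]$ is a barrier at all later stages.

\subsection{An enclosed interval}

Let $E$ be the set of directions $\theta$ such that $[\theta-\gamma,\theta+\gamma]$ is an $n$-barrier for all large $n$. By Proposition~\ref{prop:stage}(ii), every stage produces a point of $E$.

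We claim that two points of $E$ are at a distance between $3\gamma$ and $0.85\pi$. Otherwise $E$ splits into clusters of diameter at most $3\gamma$, separated by at least $0.85\pi$. Since $\Theta\le2.5\pi$, there are at most two clusters. Hence there is $\vartheta\in\overline E$ such that $E$ misses the open arc from $\vartheta$ to
\[
 \vartheta+(\Theta-6\gamma)/2=\vartheta+\pi+47\gamma.
\]
Take a large $n$ with $\vartheta+10\gamma<\theta_n<\vartheta+20\gamma$. Alternative (a) would put a point of $E$ in this arc, and so would alternative (b) with $\tau>0$. If $\tau<0$, the arc from $\theta_n$ to $\theta_n+\tau$ contains $[\vartheta-3\gamma,\vartheta+3\gamma]$, so it is not free. This contradiction proves the claim.

Let $I_0$ be the interval of length $\gamma/2$ centered midway between two such points. Every direction in $I_0$ is enclosed at all large stages. For large $n$ with $\theta_n\in I_0$, alternative (b) is therefore impossible, and alternative (a) holds.

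\subsection{Descent to a fixed circle}

For large $k$, the directions of generation $k-1$ divide $I_0$ into \emph{cells} of length $h_k=2^{2-k}\Theta$. Throughout generation $k$, each end of a cell is the center of a barrier of length $o(h_k)$. The directions of generation $k$ lie at distance at least $h_k/4$ from these ends. The sum of the tolerances $\eta_n$ over generation $k$ is also $o(h_k)$.

Fix a large $k_0$ and put $n_0=2^{k_0-1}$. Let $n\ge n_0$, let $\theta_n$ lie in the middle third of $I_0$, and let $q\in\cB^n$. Alternative (a) joins $q$ to $S_n$. For $j=n-1,\dots,n_0$, continue from $S_{j+1}$ to $S_j$ by Proposition~\ref{prop:stage}(iii), followed by alternative (a) if the path arrives at $\cB^j$.

We must check that the direction of the path stays in $I_0$. Consider its passage through generation $k$. Until it first arrives at one of the balls, its direction changes by $o(h_k)$. That arrival sweeps a free arc, which has length at most $2h_k$. From then on the path stays in one cell for the rest of the generation, because an arc leading to a dash in another cell is not free.

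Thus generation $k$ changes the direction by at most $4h_k$. For large $k_0$ these changes add up to less than $|I_0|/10$, so the construction can be carried out. We obtain a path from $q$ to $S_{n_0}$ with two properties.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item The oscillation of $N$ on it is at most $2\sum_j\eta_j\le c/100$.
\item It misses every ball $\cB^j$ of the same generation as $n$ whose direction lies in a different cell.
\end{enumerate}
For (D2), note that the path stays in its cell during its own generation. Its later pieces lie at smaller radii than all the balls of that generation.

\subsection{The contradiction}

Since $N$ is continuous, we can cover $S_{n_0}$ by finitely many closed arcs on each of which $N$ has oscillation at most $c/20$. Let $M$ be their number. In a sufficiently late generation there are more than $2M^3$ indices $n$ whose directions lie in distinct cells in the middle third of $I_0$.

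For each such $n$, the set $N(\cB^n)$ is connected and has diameter at least $c$. So $\cB^n$ contains three points whose normals are pairwise at distance at least $c/2$. Descend from these three points to $S_{n_0}$, and record the ordered triple of arcs reached. Some three indices give the same triple $(A_1,A_2,A_3)$.

Shorten each of the nine paths to its part after the last exit from its own ball. Let $C_a$ be the union of $A_a$ and the three shortened paths that end on it. Each $C_a$ is compact and path-connected. By (D1), $N$ has oscillation at most $c/10$ on $C_a$, so $C_1,C_2,C_3$ are pairwise disjoint. Each of them touches all three balls, and by (D2) none enters the interior of these balls.

The three sets and the three balls give a planar embedding of the complete bipartite graph $K_{3,3}$. This is impossible, and Theorem~\ref{thm:main} is proved.\qed

\section{Consequences for the Gauss--Codazzi system}\label{sec:consequences}

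\begin{proof}[Proof of Corollary~\ref{cor:GC}]
We use Mardare's form of the fundamental theorem of surface theory \cite{Mardare}. On a simply connected plane domain, a positive definite metric in $W^{1,\infty}_{\mathrm{loc}}$ and a symmetric tensor in $L^\infty_{\mathrm{loc}}$ that satisfy the Gauss--Codazzi equations in distributions are the fundamental forms of an immersion in $W^{2,\infty}_{\mathrm{loc}}$. Such an immersion of $g$ would contradict Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounds}]
Suppose that each disc $\{r<j\}$ has such an immersion $X_j$, normalized by $X_j(0)=0$. Then $|\nabla^2X_j|=|\II_j|\le M$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^1_{\mathrm{loc}}$ to a $C^{1,1}$ isometric immersion of the whole plane. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM}
K. Astala, T. Iwaniec, and G. Martin,
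\emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane},
Princeton University Press, 2009.

\bibitem{CHHW}
W. Cao, Q. Han, F. Huang, and D. Wang,
\emph{The isometric immersion of negatively curved surfaces with finite total curvature},
arXiv:2308.02832, 2023.

\bibitem{CHW}
W. Cao, F. Huang, and D. Wang,
\emph{Isometric immersions of surfaces with two classes of metrics and negative Gauss curvature},
Arch. Ration. Mech. Anal. \textbf{218} (2015), 1431--1457.

\bibitem{CSW}
G.-Q. Chen, M. Slemrod, and D. Wang,
\emph{Isometric immersions and compensated compactness},
Comm. Math. Phys. \textbf{294} (2010), 411--437.

\bibitem{CS}
C. Christoforou and M. Slemrod,
\emph{Isometric immersions via compensated compactness for slowly decaying negative Gauss curvature and rough data},
Z. Angew. Math. Phys. \textbf{66} (2015), 3109--3122.

\bibitem{DKM}
G. Derfner, R. Kupferman, and C. Maor,
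\emph{Branch points and non-density for finite-bending isometric immersions of hyperbolic surfaces},
arXiv:2608.10550, 2026.

\bibitem{Efimov}
N. V. Efimov,
\emph{Generation of singularities on surfaces of negative curvature},
Mat. Sb. (N.S.) \textbf{64} (1964), 286--320.

\bibitem{HanHong}
Q. Han and J.-X. Hong,
\emph{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces},
Mathematical Surveys and Monographs, vol. 130, American Mathematical Society, 2006.

\bibitem{HN}
P. Hartman and L. Nirenberg,
\emph{On spherical image maps whose Jacobians do not change sign},
Amer. J. Math. \textbf{81} (1959), 901--920.

\bibitem{Heinz}
E. Heinz,
\emph{\"Uber Fl\"achen mit eineindeutiger Projektion auf eine Ebene, deren Kr\"ummungen durch Ungleichungen eingeschr\"ankt sind},
Math. Ann. \textbf{129} (1955), 451--454.

\bibitem{Hilbert}
D. Hilbert,
\emph{Ueber Fl\"achen von constanter Gaussscher Kr\"ummung},
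Trans. Amer. Math. Soc. \textbf{2} (1901), 87--99.

\bibitem{Hong}
J.-X. Hong,
\emph{Realization in $\R^3$ of complete Riemannian manifolds with negative curvature},
Comm. Anal. Geom. \textbf{1} (1993), 487--514.

\bibitem{Kirchheim}
B. Kirchheim,
\emph{Rigidity and Geometry of Microstructures},
Habilitation thesis, University of Leipzig, 2003.

\bibitem{Kuiper}
N. H. Kuiper,
\emph{On $C^1$-isometric imbeddings. I, II},
Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem{Li20}
S. Li,
\emph{On the existence of $C^{1,1}$ isometric immersions of several classes of negatively curved surfaces into $\R^3$},
Arch. Ration. Mech. Anal. \textbf{236} (2020), 419--449.

\bibitem{Li26}
S. Li,
\emph{Existence of semiglobal $W^{2,p}$-isometric immersions for negatively curved surface metrics with unbounded second fundamental form},
arXiv:2607.18792, 2026.

\bibitem{LW}
Y. Luo and Q. Wang,
\emph{A smooth metric without local $C^2$ isometric immersions in $\R^3$},
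arXiv:2612.41924.

\bibitem{Mardare}
S. Mardare,
\emph{The fundamental theorem of surface theory for surfaces with little regularity},
J. Elasticity \textbf{73} (2003), 251--290.

\bibitem{Nash}
J. Nash,
\emph{$C^1$ isometric imbeddings},
Ann. of Math. (2) \textbf{60} (1954), 383--396.

\bibitem{OpenAI}
OpenAI,
\emph{A smooth metric with no local isometric immersion into three-space},
preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{SV}
T. L. Shearman and S. C. Venkataramani,
\emph{Distributed branch points and the shape of elastic surfaces with constant negative curvature},
J. Nonlinear Sci. \textbf{31} (2021), Paper No. 13.

\bibitem{Yau}
S.-T. Yau,
\emph{Problem section},
in Seminar on Differential Geometry, Ann. of Math. Stud., vol. 102, Princeton University Press, 1982, 669--706.

\end{thebibliography}
\end{document}
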